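\documentclass{amsart}
\usepackage{amssymb,amsfonts,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title{Effective representability of $T$-ideals by finite dimensional algebras}
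\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a nonzero $T$-ideal over a field of characteristic zero, generated by polynomials of degree at most $d$. By Kemer's representability theorem, $\Gamma$ is the ideal of identities of the Grassmann envelope of a finite dimensional superalgebra $A$. We make this theorem effective. We give a formula for such an algebra $A$ and prove that $\dim A\leq d^{C(n)}$, where $n$ is the degree of any nonzero element of $\Gamma$ and $C(n)$ is at most doubly exponential in a power of $n$. If $\Gamma$ contains a Capelli polynomial, we obtain an ordinary algebra, with an exponent that depends only on the order of that polynomial. In particular, a representing algebra can be computed from the defining identities by linear algebra. As applications we show that only finitely many cocharacter sequences occur among the $T$-ideals generated in degree at most $d$, and that the $T$-ideals with a given codimension sequence form a projective variety.
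\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic zero and let $\Gamma$ be a nonzero $T$-ideal of the free associative algebra on countably many variables. Algebras need not have a unit. One may specify $\Gamma$ by identities that generate it, or by an algebra whose identities it consists of. Kemer's representability theorem \cite{Kemer} says that the second description can always be made finite dimensional. If $\Gamma$ contains a Capelli polynomial (the \emph{affine} case), then $\Gamma=\Id(A)$ for a finite dimensional algebra $A$. In general $\Gamma=\Id(E(A))$, where $E(A)$ is the Grassmann envelope of a finite dimensional superalgebra $A$.

What does $\Gamma$ tell us about $A$? Aljadeff and Karasik \cite{AK} settled this for the semisimple part: among all representing algebras there is a least one, up to taking direct summands. For fundamental algebras, uniqueness of the semisimple part is due to Procesi \cite{ProcesiGeom}. These results do not control the radical. Neither do the proofs of Kemer's theorem (see \cite{Kemer, AKK, AGPR, Sviridova}, and \cite{BRV} for other base rings). They use Noetherian induction, or induction on the Kemer index, which is defined by the eventual stabilization of certain sequences. We are not aware of any earlier bound on $\dim A$ in terms of the degrees of the defining identities, or of a proof that such a bound exists.

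In this paper we bound the whole algebra, radical included, and we write it down. For a superalgebra $B$ let $\Gamma(B)$ be the smallest graded ideal $I$ such that $E(B/I)$ satisfies $\Gamma$. If $B$ is trivially graded, this is the usual verbal ideal.

\begin{definition}\label{def A}
Let $Y$ be a finite set of even and odd variables and let $\alpha,s\geq 0$. Put
$$\cA(Y,\alpha,s)=\bigoplus_{S}\,(S*F\langle Y\rangle)/(Y)^{s+1},\qquad A_{\Gamma}(Y,\alpha,s)=\cA(Y,\alpha,s)/\Gamma(\cA(Y,\alpha,s)).$$
Here $*$ is the free product of nonunital algebras, and $S$ runs over the split semisimple superalgebras of dimension at most $\alpha$, including $S=0$. If all the variables of $Y$ are even, we take only trivially graded $S$.
\end{definition}

Algebras of this shape go back to Kemer (see \cite{Sviridova}). The problem is to say how large $s$ must be. We say that $\Gamma$ \emph{contains the Capelli identities of order $c+1$} if it contains every multilinear polynomial that alternates in $c+1$ variables.

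\begin{theorem}\label{affine}
Let $c\geq 1$ and $d\geq 2$. There are explicit $Y,\alpha,s$, depending only on $c$ and $d$, with $Y$ even, such that the following holds. If $\Gamma$ is generated in degree at most $d$ and contains the Capelli identities of order $c+1$, then the algebra $A=A_\Gamma(Y,\alpha,s)$ satisfies
\begin{enumerate}
\item $\Id(A)=\Gamma$;
\item $\dim_F A\leq d^{C}$, where $C=2^{O(c^{16})}$.
\end{enumerate}
\end{theorem}

Our main result is the corresponding statement for arbitrary $T$-ideals.

\begin{theorem}\label{nonaffine}
Let $n,d\geq 2$. There are explicit $Y,\alpha,s$, depending only on $n$ and $d$, such that the following holds. If $\Gamma$ is generated in degree at most $d$ and contains a nonzero polynomial of degree $n$, then the superalgebra $A=A_\Gamma(Y,\alpha,s)$ satisfies
\begin{enumerate}
\item $\Id(E(A))=\Gamma$;
\item $\dim_F A\leq d^{C(n)}$, where $C(n)=2^{2^{O(n^{13})}}$.
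\end{enumerate}
\end{theorem}

The implied constants are absolute. Thus, inside any fixed proper variety, the dimension needed to represent a subvariety is \emph{polynomial} in the degree of its defining identities. One may always take $n=d$, which gives a bound in terms of $d$ alone. Moreover $A$ is obtained from the generators of $\Gamma$ by linear algebra in a finite dimensional algebra that does not depend on $\Gamma$. So over a computable field there is an algorithm that converts a finite list of identities into a representing superalgebra.

The formula for $A$ is uniform in $\Gamma$, and this allows us to study $T$-ideals in families. Let $P_k$ be the space of multilinear polynomials of degree $k$. The codimension $c_k(\Gamma)$ and the $k$th cocharacter are the dimension and the character of the $\Sym_k$-module $P_k/(P_k\cap\Gamma)$.

\begin{theorem}\label{families}
Let $F$ be algebraically closed.
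\begin{enumerate}
\item For each $d$, only finitely many cocharacter sequences occur among the $T$-ideals generated in degree at most $d$.
\item For each sequence $\mathbf c$ there is an integer $d_0$ such that every $T$-ideal with codimension sequence $\mathbf c$ is generated in degree at most $d_0$. The map $\Gamma\mapsto(\Gamma\cap P_k)_{k\leq d_0}$ identifies the set of these $T$-ideals with a closed subset of a product of Grassmannians.
\end{enumerate}
\end{theorem}

The proofs of Theorems \ref{affine} and \ref{nonaffine} do not use Kemer's theorem. We expand a polynomial $f$ in powers of the radical around a generic point of a semisimple superalgebra $S$. The Main Lemma says that if this expansion satisfies the relations imposed by $\Gamma$, and $f$ vanishes to high order on smaller algebras, then the expansion is that of an element of $\Gamma$. The required order is quadratic in $d$ and in the length of the expansion. Theorem \ref{affine} may thus be viewed as an effective noncommutative analogue of the Nullstellensatz with nilpotents of Eisenbud and Hochster \cite{EH}.

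Several of our tools are known. Small and big alternating sets are Kemer's. The action of traces on alternating polynomials is due to Razmyslov and Zubrilin \cite{Razmyslov, Zubrilin, BR}. Alternating central polynomials across simple components is a device of Giambruno and Zaicev \cite{GZ}, and we separate semisimple algebras by the covering argument of \cite{AK}. What replaces the Kemer index and the Phoenix property is an explicit projection (Lemma \ref{projection}), combined with an Artin--Rees estimate that is independent of the rank of the module (Lemma \ref{AR}).

Section \ref{prelim} sets up the expansions and Section \ref{main} proves the Main Lemma. We treat the affine case in Section \ref{sec affine}, the general case in Section \ref{sec nonaffine}, and families in Section \ref{sec families}.

\begin{remark}
The exponent $C(n)$ cannot be replaced by a constant. Let $F=\mathbb C$ and let $r$ be the largest dimension of an irreducible $\Sym_d$-module, so that $r^2\geq d!/2^d$. The submodules $M\subseteq P_d$ include a Grassmannian of dimension $\lfloor r^2/4\rfloor$. Let $\Gamma$ be generated by a generic such $M$ and by $P_{d+1}$. If $\Gamma=\Id(E(A))$, then $M$ is defined over the field generated by the structure constants of $A$. Comparing transcendence degrees gives $(\dim A)^3\geq\lfloor r^2/4\rfloor$. So any bound in terms of $d$ alone is superexponential. We do not claim that our value of $C(n)$ is close to optimal.
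\end{remark}

\section{Preliminaries}\label{prelim}

Definition \ref{def A} and the formation of identities commute with extension of scalars. So we assume from now on that $F$ is algebraically closed. We fix $d\geq2$ and a $T$-ideal $\Gamma$ generated by multilinear polynomials of degree at most $d$.

Homomorphisms and substitutions preserve parity, and $B^0,B^1$ denote the homogeneous components of a superalgebra $B$. For $f\in P_k$ and $\varepsilon\in\mathbb Z_2^k$, let $f^\varepsilon$ be obtained by giving the variables the parities $\varepsilon$ and multiplying each monomial by the sign of its permutation of the odd variables. Then $E(B)$ satisfies $f$ if and only if $B$ satisfies all the $f^\varepsilon$. Hence $\Gamma(B)$ is spanned by the elements
\begin{equation}\label{span}
u\,f^\varepsilon(w_1,\ldots,w_k)\,v\qquad(k\leq d),
\end{equation}
where $f$ is a generator of $\Gamma$, the $w_i\in B$ are homogeneous, and $u,v\in B$ may be absent. No other sign conventions are used, except in Lemma \ref{hook}.

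The simple superalgebras are the $M_{k,l}(F)$ and the $Q_k=M_k(F)\oplus\omega M_k(F)$, where $\omega$ is odd and central and $\omega^2=1$. Each is determined by the dimensions of its two homogeneous components (see \cite[Section 3]{AK}). For semisimple superalgebras we write $S'\preceq S$ if $\dim S'<\dim S$, or if the dimensions agree and $S'$ has at least as many simple components as $S$.

Fix a set $X=\{x_1,\ldots,x_m\}$ of homogeneous variables, at least one of them even, and a copy $Y=\{y_1,\ldots,y_m\}$ of it. Put $\cF=F\langle X\rangle$. If $X$ has no odd elements, all the superalgebras below are taken to be trivially graded.

\subsection*{Symbols}
Let $S=S_1\times\cdots\times S_q$ be a semisimple superalgebra, where isomorphic factors are identified with each other. Put $\alpha=\dim S$ and $\alpha_\varepsilon=\dim S^\varepsilon$. Let $e_k$ be the unit of $S_k$. In $S^+=S\oplus F1$ put $e_0=1-e_1-\cdots-e_q$. We call $0,1,\ldots,q$ the \emph{vertices}.

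Let $U=S*F\langle Y\rangle$. It is graded by the degree in $Y$, with
$$U_0=S,\qquad U_j=S^+YS^+\cdots YS^+\quad(j\text{ factors }Y),$$
and $\Gamma(U)$ is a graded ideal. Let $\cX=\prod_i S^{|x_i|}$, where $|x_i|$ is the parity of $x_i$. This is an affine space of dimension $\nu\leq m\alpha$. Let $\cO$ be its coordinate ring, $L$ the field of fractions of $\cO$, and $\xi_i\in\cO\otimes S^{|x_i|}$ the $i$th generic element.

\begin{definition}
Let $\sigma=\sigma^S:\cF\to\cO\otimes U$ be the homomorphism $x_i\mapsto\xi_i+y_i$. The component $\sigma_j(f)\in\cO\otimes U_j$ of $\sigma(f)$ is the $j$th \emph{symbol} of $f$ at $S$.
\end{definition}

The group $H=\Aut(S)$ of graded automorphisms is reductive, since its identity component consists of conjugations by even units. It acts on $\cO\otimes U$, fixing $Y$, and all symbols are $H$-invariant. We extend $\sigma$ linearly to $L\otimes\cF$.

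An element of $L\otimes U_j$ is \emph{proper} if it is killed by every even derivation that vanishes on $S$ and maps $Y$ into $S$. Equivalently, the full linearizations of its multihomogeneous components vanish as soon as one argument lies in $S$. An element $v=v(y_1,\ldots,y_m)$ of $L\otimes U_j$ is \emph{stable} if
$$v(y_1+[\kappa,\xi_1],\ldots,y_m+[\kappa,\xi_m])=v\quad\text{for every even }\kappa\in L\otimes U_1.$$
Both conditions are $L$-linear.

\begin{lemma}\label{leading}
If $\sigma_i(f)=0$ for all $i<j$, then $\sigma_j(f)$ is proper and stable.
\end{lemma}

\begin{proof}
Since $\sigma(f)=f(\xi+y)$, the derivative of $\sigma_j(f)$ along $y_i\mapsto b\in S$ equals the derivative of $\sigma_{j-1}(f)=0$ along $\xi_i\mapsto b$. So $\sigma_j(f)$ is proper.

Now work modulo $U_{>j}$. Conjugation by $1+\kappa$ fixes $f(\xi+y)=\sigma_j(f)$. It sends $\xi_i+y_i$ to $\xi_i+y_i+[\kappa,\xi_i]$ plus terms of degree at least $2$. Since the lower symbols vanish, those terms do not affect the value of $f$. So $\sigma_j(f)$ is stable.
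\end{proof}

Assume for the rest of this section that $S\neq0$. A \emph{frame} is a tuple $z$ of $\alpha_0$ even and $\alpha_1$ odd words in $X$, each of length at most $\alpha$. Let $\Delta(z)\in\cO$ be the determinant of $\sigma_0(z)$ with respect to a fixed homogeneous basis of $S$, chosen as a union of bases of the $S_k$. Let $D\subseteq\cO$ be the ideal generated by the $\Delta(z)$. The subalgebra generated by a point of $\cX$ is spanned by words of length at most $\alpha$. So the zero set $Z$ of $D$ consists of the points that do not generate $S$.

\begin{lemma}\label{small}
Suppose $\sigma^{S'}_i(f)=0$ whenever $\dim S'<\alpha$ and $i\leq s'$.
\begin{enumerate}
\item For $i\leq s'$ and $1\leq k\leq q$ we have $\sigma_i(f)\in\cO\otimes(S_k)$, where $(S_k)$ is the ideal of $U$ generated by $S_k$.
\item Let $K_1=\nu(\alpha+2)^{2\nu}$. If $k\geq1$ and $s'\geq\alpha(K_1k+s)$, then $\sigma_i(f)\in D^k\otimes U_i$ for all $i\leq s$.
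\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $U/(S_k)=(S/S_k)*F\langle Y\rangle$.

For (2), let $\mathfrak m$ be the maximal ideal of a point of $Z$. Put $B=(\cO/\mathfrak m^{K_1k})\otimes(U/U_{>s})$, and let $B'$ be its subalgebra generated by the $\xi_i+y_i$. The kernel $I$ of $B\to S$ satisfies $I^{K_1k+s}=0$, and the image of $B'$ in $S$ has dimension less than $\alpha$. Hence the radical $J$ of $B'$ satisfies $J^{\alpha(K_1k+s)}=0$, and $S'=B'/J$ has dimension less than $\alpha$. By the Wedderburn--Malcev theorem for superalgebras, every evaluation of $f$ in $B'$ is a specialization of $\sum_{i\leq s'}\sigma_i^{S'}(f)=0$.

Thus the coefficients of $\sigma_0(f),\ldots,\sigma_s(f)$ vanish to order $K_1k$ at every point of $Z$. If $D=0$, they are zero. Otherwise we use two facts. A polynomial that vanishes to order $\nu r$ at every point of $Z$ lies in $(\sqrt D)^r$ \cite{ELS}. Also, $D$ is generated in degree at most $\alpha^2$, so $g^{(\alpha+2)^{2\nu}}\in D$ for all $g\in\sqrt D$ \cite{Kollar}. By polarization, $(\sqrt D)^{(\alpha+2)^{2\nu}}\subseteq D$. The result follows.
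\end{proof}

\subsection*{Polynomials that act as scalars}
Consider the $H$-invariant idempotent
$$\be=\sum_\pi e_{\pi(1)}\otimes\cdots\otimes e_{\pi(q)}\in S^{\otimes q},$$
where $\pi$ runs over the permutations with $S_{\pi(k)}\cong S_k$ for all $k$. In the next lemma $z$ and $z'$ are disjoint sets of \emph{variables}, each with $\alpha_0$ even and $\alpha_1$ odd members. Alternation always permutes variables of the same parity.

\begin{lemma}\label{Theta}
For every $p\in\cO^H$ there is an element $\Theta_p\in(F\langle X,z,z'\rangle^0)^{\otimes q}$, multilinear in $z\cup z'$ and alternating in $z$ and in $z'$, with the following properties.
\begin{enumerate}
\item Its value at $x_i=\xi_i$ and at arbitrary values of $z,z'$ in $S$ is $\Delta(z)\Delta(z')\,p\,\be$.
\item It vanishes on every semisimple $S'\preceq S$ that is not isomorphic to $S$.
\end{enumerate}
The element $\Theta_1$ can be chosen not to involve $X$.
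\end{lemma}

\begin{proof}
Suppose first that $S$ is simple. By Formanek's theorem \cite{Formanek}, $M_k(F)$ has a multilinear central polynomial in $2k^2$ variables that alternates in two sets of $k^2$ variables. Up to a nonzero constant, its value is $\Delta(z)\Delta(z')\cdot1$. This gives $\Theta_1$ when $S$ is a matrix superalgebra. For $Q_k$ take the product of one copy in even variables and one in odd variables.

Let $u,v$ be words in $X$, possibly empty, with $uv$ even. Summing the substitutions $z_l\mapsto uz_lv$ over the variables $z_l\in z$ of parity $\varepsilon$ preserves the alternation. It multiplies the value by the trace $t_\varepsilon(u,v)$ of the operator $b\mapsto u(\xi)\,b\,v(\xi)$ on $S^\varepsilon$. So it suffices to show that these traces generate $\cO^H$.

For $S=M_{k,l}(F)$, the invariants of $GL_k\times GL_l$ are generated by $\tr u$ and $\str u$ for even words $u$ \cite{LP}. We have $t_0(u,v)+t_1(u,v)=\tr u\tr v$ and $t_0(u,v)-t_1(u,v)=\str u\str v$. If $k\neq l$, we recover $\tr u$ and $\str u$ by taking $v$ empty. If $k=l$, conjugation by an odd unit changes the sign of $\str$, so $\cO^H$ is generated by the $\tr u$ and the $\str u\str v$.

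For $S=Q_k$, identify both homogeneous components with $M_k(F)$. The invariants of $GL_k$ are generated by traces of words \cite{ProcesiInv}, and $\omega\mapsto-\omega$ changes the sign of the traces of odd words. So $\cO^H$ is generated by the $\tr u$ with $u$ even and the $\tr u\tr v$ with $u,v$ odd. These are multiples of the $t_0(u,v)$.

Now let $S$ be arbitrary. Write $p$ as a sum of products $p_1\cdots p_q$, where $p_k$ is an $\Aut(S_k)$-invariant function of the components in $S_k$. Split $z$ and $z'$ into blocks $z^{(k)}$, $z'^{(k)}$ of the graded dimension of $S_k$. Let $\vartheta_k(z^{(k)},z'^{(k)})$ be the polynomial constructed above for $S_k$ and $p_k$. Alternate $\vartheta_1\otimes\cdots\otimes\vartheta_q$ over $z$ and over $z'$, and sum over the products that make up $p$.

Evaluate $z,z'$ on a homogeneous basis of $S'\preceq S$ adapted to its simple components, and suppose that the value is nonzero. By the alternation, $z$ takes $\alpha$ distinct values, so $\dim S'=\alpha$ and these values form a basis. In a nonzero term, all of $z^{(k)}\cup z'^{(k)}$ is evaluated in a single component $S'_{\pi(k)}$. The map $\pi$ is surjective and $S'$ has at least $q$ components, so $\pi$ is bijective. Then $S'_{\pi(k)}$ has the graded dimension of $S_k$, whence $S'\cong S$. This proves (2).

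For $S'=S$, evaluate $z$ and $z'$ on the fixed basis. The sign of the block permutation $\pi$ occurs once for $z$ and once for $z'$, and $p$ is invariant under $\pi$. So the value is $p\,\be$ times a nonzero constant independent of $p$. We normalize to obtain (1).
\end{proof}

We extend $\sigma$ to a homomorphism $\cF^{\otimes q}\to\cO\otimes U^{\otimes q}$, graded by the total degree in $Y$.

\begin{corollary}\label{theta}
Let $r\geq1$ and $p\in(D^{2r})^H$. There is $\theta_p\in(\cF^0)^{\otimes q}$ such that
\begin{enumerate}
\item $\sigma_0(\theta_p)=p\,\be$;
\item $\sigma_i(\theta_p)\in D^{2r-2i}\otimes U^{\otimes q}$ for $i\leq r$;
\item $\sigma^{S'}_i(\theta_p)=0$ for $i<r$, if $S'\preceq S$ and $S'\not\cong S$.
\end{enumerate}
\end{corollary}

\begin{proof}
Automorphisms preserve the trace form of $S$, so they have determinant $\pm1$. Hence $\Delta(z)\Delta(z')\in\cO^H$ for all frames $z,z'$. Applying the Reynolds operator, we write $p$ as a sum of terms $p'\prod_{l=1}^r\Delta(z_l)\Delta(z_l')$, where $p'\in\cO^H$ and the $z_l,z_l'$ are frames. Let $\theta_p$ be the corresponding sum of the products $\Theta_{p'}(z_1,z_1')\prod_{l\geq2}\Theta_1(z_l,z_l')$. In the $i$th symbol of such a product, at least $r-i$ factors contribute their zeroth symbol. The three statements now follow from Lemma \ref{Theta}.
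\end{proof}

\section{The Main Lemma}\label{main}

We keep the notation of Section \ref{prelim}, with $S\neq0$. Put
$$K(m,\alpha)=(m\alpha+2)^{3(m\alpha+2)}.$$

\begin{lemma}[Main Lemma]\label{main lemma}
Let $s\geq0$ and $f\in\cF$. Suppose that
\begin{enumerate}
\item $\sigma_i(f)\in\cO\otimes\Gamma(U)$ for $i\leq s$;
\item $\sigma_i^{S'}(f)=0$ whenever $\dim S'<\alpha$ and $i\leq K(m,\alpha)(s+d)^2$.
\end{enumerate}
Then there is $\gamma\in\Gamma(\cF)$ such that, for all $i\leq s$, we have $\sigma_i(\gamma)=\sigma_i(f)$, and $\sigma_i^{S'}(\gamma)=0$ for every $S'\preceq S$ with $S'\not\cong S$.
\end{lemma}

If $D=0$, then Lemma \ref{small}(2) with $k=1$ shows that we may take $\gamma=0$. So assume $D\neq0$. We will construct $\gamma$ one symbol at a time, from polynomials of the following kind.

\begin{definition}
A \emph{template of order $j$} is a multilinear graded polynomial $T(u_1,\ldots,u_q;t_1,t_2,\ldots)$, with the $u_k$ even, that satisfies two conditions. First, it lies in $\Gamma(F\langle u,t\rangle)$. Second, it alternates in $j$ disjoint \emph{big sets} of variables $t_l$, each consisting of $\alpha_\varepsilon+1$ variables of one parity $\varepsilon$.
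\end{definition}

Let $T$ be a template of order $j$. Given $\theta\in(\cF^0)^{\otimes q}$ and homogeneous values $w=(w_l)$ in $\cF$ for the variables $t_l$, we obtain by multilinearity an element $T(\theta;w)\in\Gamma(\cF)$. Let $\langle T;w\rangle\in\cO\otimes U_j$ be the component of degree $j$ of $T(\be;\sigma(w))$. A big set cannot be evaluated entirely in $\cO\otimes S$ without giving zero. Hence
\begin{equation}\label{template symbol}
\sigma_i(T(\theta_p;w))=0\quad(i<j),\qquad\sigma_j(T(\theta_p;w))=p\,\langle T;w\rangle.
\end{equation}
Taking $p\neq0$, we see that $\langle T;w\rangle$ is $H$-invariant, and it is stable by Lemma \ref{leading}.

Let $\cM_j$ be the $\cO$-module spanned by all the $\langle T;w\rangle$ with $T$ of order $j$. Its elements are stable. By multilinearity it also contains $\langle T;w\rangle$ when the $w_l$ are taken in $\cO\otimes\cF$. Let $W_j$ be the space of proper elements of $U_j$ that lie in $\Gamma(U)\cap(S_1)\cap\cdots\cap(S_q)$.

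\begin{lemma}\label{projection}
Let $t\geq5j+d+2\alpha+2$, and let $z$ be a frame with $\Delta=\Delta(z)\neq0$. There is an $\cO$-linear map
$$P_z:\cO\otimes W_j\longrightarrow\cM_j\cap(\cO\otimes W_j)$$
such that $P_z(v)=\Delta^tv$ whenever $v$ is stable.
\end{lemma}

\begin{proof}
\emph{Step 1: definition of $P_z$.} Cramer's rule for the frame $z$ gives an even linear map $\rho:S\to\Delta^{-1}\cO\otimes\cF$ with $\sigma_0(\rho(b))=b$. Put $\rho(1)=1$ and extend $\rho$ linearly over $\cO$. Choose an even separability idempotent $\sum_ra_r\otimes b_r$ of $S^+$, with $a_r,b_r$ homogeneous. Thus $\sum a_rb_r=1$, and $\sum ba_r\otimes b_r=\sum a_r\otimes b_rb$ for all $b\in S$. Set
$$w_i=\sum_r\rho(a_r)\bigl(\rho(b_r)x_i-\rho(b_r\xi_i)\bigr),\qquad\kappa=\sum_ra_r\,\sigma_1(\rho(b_r)).$$
Then $w_i\in\Delta^{-2}\cO\otimes\cF$ and $\sigma_0(w_i)=0$, while
$$\sigma_1(w_i)=\kappa\xi_i+y_i-\sum_ra_r\,\sigma_1(\rho(b_r\xi_i))=y_i+[\kappa,\xi_i]=:y_i'.$$
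Define $P_z(v)=\Delta^t\,v(y_1',\ldots,y_m')$. Clearly $P_z(v)=\Delta^tv$ if $v$ is stable.

The substitution $y\mapsto y'$ is an endomorphism of $L\otimes U$ that fixes $S$. So it preserves $L\otimes\Gamma(U)$ and the ideals $L\otimes(S_k)$. It also preserves properness, because a derivation that maps $Y$ into $S$ maps each $y_i'$ into $L\otimes S$. Hence it preserves $L\otimes W_j$. It remains to prove that $\Delta^tg(y')\in\cM_j$ for $g\in W_j$.

\emph{Step 2: reduction.} Linearize the multihomogeneous components of $g$, and expand each argument $t_l$ as $\sum_{a,b}e_at_le_b$. It then suffices to show that $\Delta^tg(y'_{i_1},\ldots,y'_{i_j})\in\cM_j$ for every nonzero multilinear $g\in U'=S*F\langle t_1,\ldots,t_j\rangle$ with the following properties:
\begin{enumerate}
\item[(a)] $g$ lies in $\Gamma(U')$ and in the ideal generated by each $S_k$;
\item[(b)] $g$ vanishes as soon as one argument lies in $S$;
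\item[(c)] $g=g(e_{a_1}t_1e_{b_1},\ldots,e_{a_j}t_je_{b_j})$ for certain vertices $a_l,b_l$.
\end{enumerate}
Call $t_l$ a \emph{bridge} if $a_l\neq b_l$. When $j\geq1$, a nonzero monomial of $g$ traces a walk that uses each edge $(a_l,b_l)$ once. By (a), this walk visits all the vertices $1,\ldots,q$. So one of the following holds:
\begin{enumerate}
\item[(i)] each of the vertices $1,\ldots,q$ is an end of some bridge;
\item[(ii)] $q=1$ and $e_1g=g$.
\end{enumerate}
When $j=0$, condition (a) forces (ii).

\emph{Step 3: the templates.} Take $j$ copies of $\Theta_1$ in disjoint sets of variables $z_l,z_l'$, and put
$$\Xi=(u_1\otimes\cdots\otimes u_q)\,\Theta_1(z_1,z_1')\cdots\Theta_1(z_j,z_j')=\sum\Xi_1\otimes\cdots\otimes\Xi_q.$$
In case (ii), let $\Phi=\Xi\,g$. In case (i), choose for each $k\in\{1,\ldots,q\}$ a bridge $t_l$ with $a_l=k$ or $b_l=k$. Multiply the argument $t_l$ of $g$ by $e_k\Xi_ke_k$, on the left if $a_l=k$ and on the right if $b_l=k$. Do this for all $k$ at once, sum over the terms of $\Xi$, and call the result $\Phi$. In both cases put
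$$\Psi=\prod_{l=1}^j\Bigl(1-\sum_{\zeta}\tau(t_l,\zeta)\Bigr)\Phi,$$
where $\zeta$ runs over the variables of $z_l$ that have the parity of $t_l$, and $\tau$ interchanges two variables. Then $\Psi$ alternates in $j$ big sets.

By (a) and \eqref{span}, $g$ is a sum of expressions $uf^\varepsilon(\ldots)v$ in at most $d+2$ monomials of $U'$. Each such expression contains at most $j+d+2$ homogeneous constants from $S$. The idempotents that we inserted add at most $2q$ constants. Replace every constant by a new variable. This exhibits $\Psi$ as a sum of templates of order $j$, in each of which at most $j+d+2+2q$ variables are specialized to elements of $S$.

\emph{Step 4: evaluation.} In these templates substitute $\rho(b)$ for the variable that replaced a constant $b$. Substitute the frame $z$ for every $z_l$ and $z_l'$, and $w_{i_l}$ for $t_l$. Let $v$ be the sum of the resulting elements $\langle T;\cdot\,\rangle$. Clearing denominators, we have
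$$\Delta^{2j+(j+d+2+2q)}\,v\in\cM_j.$$
Since $\sigma_0(w_i)=0$, the $j$ elements $w_{i_l}$ account for the whole degree $j$. So $v$ is the value of $\Psi$ at $u=\be$, $z_l=z_l'=\sigma_0(z)$ and $t_l=y'_{i_l}$.

Consider a term of $\Psi$ that involves a transposition $\tau(t_l,\zeta)$. The position of $t_l$ is then occupied by an element of $\cO\otimes S$. If nothing was inserted next to $t_l$, the term vanishes by (b). Otherwise $t_l$ is a bridge. Its position is flanked by $e_{a_l}$ and $e_{b_l}$, and $e_{a_l}Se_{b_l}=0$, so the term vanishes again.

Hence $v$ is the value of $\Phi$. The value of $\Xi$ is $\Delta^{2j}\be$, and multiplying $\be$ by $e_1\otimes\cdots\otimes e_q$ gives $e_1\otimes\cdots\otimes e_q$. Therefore $v=\Delta^{2j}g(y'_{i_1},\ldots,y'_{i_j})$. As $q\leq\alpha$, the lemma follows.
\end{proof}

The dimension of $W_j$ can be exponential in $j$. We therefore need an Artin--Rees estimate that does not depend on the rank. Its proof follows the usual pattern of Skoda-type arguments \cite[Section 9.6]{Lazarsfeld}; compare also the uniform Artin--Rees theorem of \cite{EHu}.

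\begin{lemma}\label{AR}
Let $\cO$ be a polynomial ring in $\nu\geq1$ variables over $F$, and let $D$ be an ideal generated by finitely many nonzero elements $\Delta_i$. Let $C_0$ be a finitely generated free $\cO$-module, $M\subseteq C_0$ a submodule and $v\in C_0$. Suppose there are $\cO$-linear maps $P_i:C_0\to M$ that act on $M+\cO v$ as multiplication by $\Delta_i^t$. Put $\ell=(\nu+1)t+\nu$. If $k\geq\ell$ and $v\in D^kC_0$, then $v\in D^{k-\ell}M$.
\end{lemma}

\begin{proof}
Take a resolution $\cdots\to C_2\to C_1\to M\to0$ by finitely generated free modules, and write $\phi_r:C_r\to C_{r-1}$ for the maps, $r\geq1$. Fix $i$ and lift $P_i$ to $h_0:C_0\to C_1$. Since $\phi_1(\Delta_i^t-h_0\phi_1)=0$, we can construct successively maps $h_r:C_r\to C_{r+1}$ with
\begin{equation}\label{homotopy}
\phi_{r+1}h_r+h_{r-1}\phi_r=\Delta_i^t\qquad(r\geq1).
\end{equation}

Let $V\to\operatorname{Spec}\cO$ be a log resolution of $D$, with $D\cO_V=\cO_V(-G)$ and relative canonical divisor $K_V$. Put $\cL_a=\cO_V(K_V-aG)$. The multiplier ideal of $D^a$ is $H^0(V,\cL_a)$. Local vanishing and Skoda's theorem \cite[Theorems 9.4.1 and 9.6.21]{Lazarsfeld} give, for $a\geq\nu$,
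\begin{equation}\label{vanishing}
H^r(V,\cL_a)=0\quad(r>0),\qquad D^a\subseteq H^0(V,\cL_a)\subseteq D^{a-\nu}.
\end{equation}
Let $\cB_r(a)$ and $\cZ_{r+1}(a)$ be the image and the kernel of the sheaf map $C_{r+1}\otimes\cL_a\to C_r\otimes\cL_a$. These sheaves increase as $a$ decreases. By \eqref{vanishing}, the connecting map
\begin{equation}\label{connecting}
H^r(\cB_r(a))\to H^{r+1}(\cZ_{r+1}(a))
\end{equation}
is injective for $r\geq1$ and $a\geq\nu$.

The variety $V$ is covered by the open sets on which $\Delta_i$ generates $\cO_V(-G)$. On such a set, \eqref{homotopy} shows that a section $w$ of $\cZ_r(a+t)$ equals $\phi_{r+1}(h_rw/\Delta_i^t)$. Hence
$$\cZ_r(a+t)\subseteq\cB_r(a)\subseteq\cZ_r(a)\qquad(r\geq1).$$
In the same way $v=\phi_1(h_0v/\Delta_i^t)$ locally, so $v\in H^0(\cB_0(k-t))$.

Put $k'=k-(\nu+1)t\geq\nu$. We claim that for $1\leq r\leq\nu+1$ the natural map
$$H^r(\cZ_r(k'+(\nu+1-r)t))\to H^r(\cZ_r(k'))$$
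is zero. For $r=\nu+1$ this holds because $\dim V=\nu$. For $r\leq\nu$ the map factors through $H^r(\cB_r(k'+(\nu-r)t))\to H^r(\cB_r(k'))$. That map is zero by the claim for $r+1$ and the injectivity of \eqref{connecting}.

Since $k-t=k'+\nu t$, the case $r=1$ shows that $v$, viewed as a section of $\cB_0(k')$, has zero image in $H^1(\cZ_1(k'))$. So $v$ lifts to $C_1\otimes H^0(V,\cL_{k'})\subseteq D^{k'-\nu}C_1$, as required.
\end{proof}

\begin{proof}[Proof of the Main Lemma]
Put
$$t=5s+d+2\alpha+2,\quad\ell=(\nu+1)t+\nu,\quad\lambda=\ell+2s+2,\quad k_j=(s+1-j)\lambda.$$
We have $t\leq6\alpha(s+d)$ and $\lambda\leq20\nu\alpha(s+d)$. Hence
$$\alpha(K_1k_0+s)\leq21\nu^2\alpha^2(\alpha+2)^{2\nu}(s+d)^2\leq K(m,\alpha)(s+d)^2.$$
By Lemma \ref{small}(2), $\sigma_i(f)\in D^{k_0}\otimes U_i$ for $i\leq s$.

We construct $\gamma_0,\ldots,\gamma_s\in\Gamma(\cF)$ such that $\sigma_i^{S'}(\gamma_j)=0$ for $i\leq s$ and for all $S'\preceq S$ with $S'\not\cong S$, and such that $f_j=f-\gamma_0-\cdots-\gamma_{j-1}$ satisfies
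\begin{equation}\label{induction}
\sigma_i(f_j)=0\quad(i<j),\qquad\sigma_i(f_j)\in D^{k_j}\otimes U_i\quad(i\leq s).
\end{equation}
This holds for $j=0$. Assume it for some $j\leq s$, and put $v=\sigma_j(f_j)$.

By Lemma \ref{leading}, $v$ is proper and stable. By hypothesis (1) it lies in $\cO\otimes\Gamma(U)$. The symbols of $f_j$ up to order $s$ vanish at all $S'$ of smaller dimension, so Lemma \ref{small}(1) applies. Thus $v\in D^{k_j}\otimes W_j$.

By Lemma \ref{projection}, we may apply Lemma \ref{AR} to $C_0=\cO\otimes W_j$ and $M=\cM_j\cap C_0$. We obtain $v\in D^{2r}\cM_j$, where $r=\lfloor(k_j-\ell)/2\rfloor\geq s+1$. Write
$$v=\sum_ap_a\langle T_a;w_a\rangle,\qquad p_a\in D^{2r},$$
with the entries of $w_a$ in $\cF$. Both $v$ and the $\langle T_a;w_a\rangle$ are $H$-invariant. Applying the Reynolds operator, we may assume $p_a\in(D^{2r})^H$. Put
$$\gamma_j=\sum_aT_a(\theta_{p_a};w_a)\in\Gamma(\cF).$$
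By \eqref{template symbol}, $\sigma_i(\gamma_j)=0$ for $i<j$ and $\sigma_j(\gamma_j)=v$.

Each summand of $\gamma_j$ is linear in $\theta_{p_a}$. So for $i\leq s$, Corollary \ref{theta} gives $\sigma_i(\gamma_j)\in D^{2r-2s}\otimes U_i$, and $\sigma_i^{S'}(\gamma_j)=0$ for $S'\preceq S$ with $S'\not\cong S$. As $2r-2s\geq k_{j+1}$, this proves \eqref{induction} for $j+1$. Finally, take $\gamma=\gamma_0+\cdots+\gamma_s$.
\end{proof}

\section{The proof of the affine case}\label{sec affine}

The Main Lemma lets us pass from small semisimple algebras to larger ones. To know where to stop, we need a matrix algebra of explicit size whose identities all lie in the given $T$-ideal. We obtain one by the method of Razmyslov and Zubrilin (see \cite{BR} for an exposition), keeping track of the error terms.

\begin{proposition}\label{matrices}
If a $T$-ideal $I$ contains the Capelli identities of order $c+1$, then $\Id(M_N(F))\subseteq I$ for $N=9c^4$.
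\end{proposition}

\begin{proof}
Let $\mathbb F$ be the free algebra on countably many variables and put $I_a=\Id(M_a(F))$. Let $\cC(a_1,\ldots,a_{c+2})$ be the $T$-ideal spanned by the values of the multilinear polynomials that alternate in disjoint sets of sizes $a_1,\ldots,a_{c+2}$. We claim that for $a\geq1$
\begin{equation}\label{chip}
I_a\,\mathbb F\cdot\cC(a,a,a_3,\ldots)\subseteq\cC(a+1,a-1,a_3,\ldots).
\end{equation}
Trivially, $I_c\,\mathbb F\cdot\cC(0,0,a_3,\ldots)\subseteq\cC(1,0,a_3,\ldots)$.

Assume the claim. As long as all $c+2$ sizes are at most $c$, two of them are equal. Since $I_c\subseteq I_a$ for $a\leq c$, multiplication by $I_c\,\mathbb F$ then increases $\sum a_i^2$. So with $e=(c+2)c^2+1$ we get $I_c^{2e+1}\subseteq(I_c\,\mathbb F)^e\,\mathbb F\subseteq I$. By Lewin's theorem, $I_c^{2e+1}$ is the ideal of identities of the block triangular matrices with $2e+1$ diagonal blocks of size $c$ \cite[Section 1.9]{GZ}. As $c(2e+1)\leq9c^4$, the proposition follows.

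To prove \eqref{chip}, write $\equiv$ for congruence modulo its right hand side. All the polynomials below alternate in fixed sets of sizes $a_3,a_4,\ldots$, which are left untouched. Let $v=(v_1,\ldots,v_a)$ and $v'=(v_1',\ldots,v_a')$ be the first two sets, and let $v_0$ be another variable. Let $z,z'$ denote polynomials in further variables, and let $Z_u$ be the substitution $u\mapsto zu$. Put $\delta_z=\sum_iZ_{v_i}$ and $\delta_z'=\sum_jZ_{v_j'}$.

Suppose $g$ alternates in $v'$, is linear in a variable $u$, and alternates in $a-1$ other variables. Then
\begin{equation}\label{cramer}
g\equiv\sum_j\tau(u,v_j')\,g,
\end{equation}
because the difference alternates in $v'\cup\{u\}$. The same holds with $v$ in place of $v'$. So if $f$ alternates in both $v$ and $v'$, then
$$\delta_zf\equiv\sum_{i,j}\tau(v_i,v_j')Z_{v_i}f=\sum_{i,j}Z_{v_j'}\tau(v_i,v_j')f\equiv\delta_z'f.$$
The operators $\delta$ commute with the operators $\delta'$. Hence, on such $f$, the operators $\delta$ commute with each other up to $\equiv$. Since $[\delta_z,\delta_{z'}]=\delta_{z'z}-\delta_{zz'}$, we also have $\delta_{zz'}f\equiv\delta_{z'z}f$.

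Let $\epsilon_k$ be the $k$th elementary symmetric function of the commuting operators $Z_{v_1'},\ldots,Z_{v_a'}$, and let $\epsilon_k^{(j)}$ be the one that omits $Z_{v_j'}$. For $g$ and $u$ as above, \eqref{cramer} gives
$$\epsilon_kg\equiv\sum_j\bigl(\epsilon_k^{(j)}+Z_u\epsilon_{k-1}^{(j)}\bigr)\tau(u,v_j')\,g.$$
Apply $(-1)^kZ_u^{a-k}$ and sum over $k$. The right hand side telescopes, and we get
\begin{equation}\label{CH}
\sum_{k=0}^a(-1)^kZ_u^{a-k}\epsilon_k\,g\equiv0.
\end{equation}

Now consider, up to $\equiv$, the polynomials that are linear in $v_0$ and alternate in $v$ and in $v'$. The free algebra with trace acts on them from the right, with $z$ acting as $Z_{v_0}$ and $\tr z$ as $\delta_z$. Let $\chi(z)$ be the Cayley--Hamilton polynomial of degree $a$. By Newton's formulas, its coefficients act as the operators $(-1)^k\epsilon_k$. So $\chi(z)$ acts as zero, by \eqref{CH} with $u=v_0$. Likewise $\tr(\chi(z)z')$ acts as zero: take \eqref{CH} with $u=v_i$, substitute $v_i\mapsto z'v_i$, and sum over $i$.

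By the Razmyslov--Procesi theorem \cite{Razmyslov, ProcesiInv}, the elements $\chi(z)$ and $\tr(\chi(z)z')$ generate the ideal of trace identities of $M_a(F)$. Hence $I_a$ acts as zero. Applying this to $v_0f$, with $f$ alternating in $v$ and $v'$, we obtain \eqref{chip}.
\end{proof}

\begin{theorem}\label{fg}
Suppose that $R=\cF/\Gamma(\cF)$, as an ungraded algebra, satisfies the Capelli identities of order $c+1$. Put
\begin{equation}\label{parameters}
\alpha=162c^8,\qquad K=K(m,\alpha),\qquad s=(2Kd)^{2^{\alpha^2}}.
\end{equation}
Then every $f\in\cF$ that is a graded identity of $A=A_\Gamma(Y,\alpha,s)$ lies in $\Gamma(\cF)$.
\end{theorem}

\begin{proof}
Divide the semisimple superalgebras of dimension at most $\alpha$ into classes, according to their dimension and their number of simple components. Number the classes $0,1,\ldots,b$ increasingly with respect to $\preceq$. Class $0$ is $\{0\}$, and $b\leq\alpha^2$.

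Put $s_b=0$ and $s_{i-1}=K(s_i+d)^2$. Then $2K(s_{i-1}+d)\leq(2K(s_i+d))^2$, so $s_0\leq s$. Let $\mathcal I_i$ be the set of $f\in\cF$ such that $\sigma_j^S(f)=0$ for all $j\leq s_i$ and all $S$ of class at most $i$.

Let $f$ be a graded identity of $A$. Evaluating at $x_i=a_i+y_i$, for all points $(a_i)\in\cX$, we see that $\sigma_j^S(f)\in\cO\otimes\Gamma(U)$ whenever $j\leq s$ and $\dim S\leq\alpha$. This property survives if we subtract from $f$ an element of $\Gamma(\cF)$. We show by induction on $i$ that $f\in\Gamma(\cF)+\mathcal I_i$.

For $S=0$ the symbols are the homogeneous components of $f$, which settles the case $i=0$. For the inductive step we may assume $f\in\mathcal I_{i-1}$. For each $S$ of class $i$, up to isomorphism, apply the Main Lemma with $s_i$ in place of $s$, and let $\gamma_S$ be the resulting element. Up to order $s_i$, its symbols agree with those of $f$ at $S$, and vanish at every other algebra of class at most $i$. Hence $f-\sum_S\gamma_S\in\mathcal I_i$.

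It remains to show that $\mathcal I_b\subseteq\Gamma(\cF)$. Let $N=9c^4$. An element of $\mathcal I_b$ is a graded identity of $Q_N$, which has dimension $\alpha$ (or of $M_N(F)$, if $X$ is even). So it is an ordinary identity of $M_N(F)$. By Proposition \ref{matrices} it is an identity of $R$, and therefore it lies in $\Gamma(\cF)$.
\end{proof}

We now estimate the dimension. If $\Gamma$ contains a nonzero polynomial of degree $n$, then $c_k(\Gamma)\leq n^{2k}$ by Regev's theorem \cite[Section 4.2]{GZ}. Let $B$ be a superalgebra with $\Gamma(B)=0$. For each of the $2^k$ choices of parities, the multilinear graded polynomials of degree $k$ span a space of dimension at most $c_k(\Gamma)$ modulo the identities of $B$. Hence the ordinary codimensions of $B$ satisfy
\begin{equation}\label{codim}
c_k(\Id(B))\leq(2n^2)^k.
\end{equation}
In particular $B$ satisfies an ordinary identity of degree $6n^2$.

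\begin{lemma}\label{dimension}
Let $\alpha,s$ be as in \eqref{parameters}. Suppose that $m\leq\alpha$ and that $\Gamma$ contains a nonzero polynomial of degree $n\leq\alpha$. Then $\dim A_\Gamma(Y,\alpha,s)\leq d^C$, where $C=2^{O(c^{16})}$.
\end{lemma}

\begin{proof}
The summand that corresponds to $S$ is spanned by words of length at most $2s+1$ in at most $2\alpha$ generators. It satisfies an identity of degree $6n^2$. By Shirshov's theorem, with the estimate of Belov and Kharitonov \cite{BK}, we need only the words that are products of at most $\alpha\,2^{O(\log^2(2n))}$ powers of words of length less than $6n^2$. There are at most $(2\alpha)^{6n^2}(2s+2)$ choices for each power, and at most $(2\alpha+1)^\alpha$ choices for $S$. Since $s\leq d^{2^{O(\alpha^2)}}$, the dimension is at most $d^{2^{O(\alpha^2)}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{affine}]
Let $X$ consist of $m=c$ even variables, and take $\alpha,s$ as in \eqref{parameters}. The cocharacters of $\Gamma$ involve only diagrams with at most $c$ rows, so $R=\cF/\Gamma(\cF)$ satisfies $\Id(R)=\Gamma$ \cite[Section 4.6]{GZ}. By Theorem \ref{fg}, $R$ is a subdirect product of subalgebras of $A$. Hence $\Id(A)\subseteq\Gamma$. The reverse inclusion holds because $\Gamma(A)=0$. Part (2) is Lemma \ref{dimension} with $n=2c+1$.
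\end{proof}

\section{Nonaffine algebras}\label{sec nonaffine}

To prove Theorem \ref{nonaffine} we choose $X$ so that $\cF/\Gamma(\cF)$ determines $\Gamma$, and we bound the order of its Capelli identity. The three lemmas below are known arguments of Amitsur and Regev \cite{AmR} and of Kemer (see \cite{Kemer, BR}). We include them for the sake of the constants.

Suppose $\Gamma$ contains a nonzero polynomial of degree $n$. Put
$$\beta=2n^2,\qquad h=6\beta^3,\qquad r=h^2,\qquad c=r+(2h)^r.$$
Let $\mathfrak a$ be the minimal two-sided ideal of $F\Sym_r$ that corresponds to the $h\times h$ square diagram.

\begin{lemma}\label{square}
Let $I$ be a $T$-ideal with $c_k(I)\leq\beta^k$ for all $k$. If a polynomial $f$ is multilinear in $t_1,\ldots,t_r$, and $\Sym_r$ permutes these variables, then $\mathfrak af\subseteq I$.
\end{lemma}

\begin{proof}
It suffices to consider the monomials $u_0t_{\pi(1)}u_1\cdots t_{\pi(r)}u_r$, where the $u_i$ are variables, a fixed subset of which is omitted. Modulo $I$ they span a $\Sym_r$-module of dimension at most $\beta^{2r+1}$. By the hook formula, the irreducible module of the square has dimension at least $r!/(2h)^r\geq(h/2e)^r>\beta^{3r}$. So it does not occur.
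\end{proof}

Let $X$ consist of $h$ even and $h$ odd variables, and put $R=\cF/\Gamma(\cF)$.

\begin{lemma}\label{hook}
We have $\Id(E(R))=\Gamma$.
\end{lemma}

\begin{proof}
Let $V$ be the span of $X$, and let $\Sym_k$ act on $V^{\otimes k}$ with the sign rule. The map $f\otimes v\mapsto f^\varepsilon(v)$ identifies $(P_k/(P_k\cap\Gamma))\otimes_{\Sym_k}V^{\otimes k}$ with the component of degree $k$ of $R$. By Lemma \ref{square}, no diagram in the cocharacter of $\Gamma$ contains the $h\times h$ square. Every irreducible module with such a diagram occurs in $V^{\otimes k}$ \cite{BeR}. So if $f\in P_k$ is not in $\Gamma$, then some $f^\varepsilon(v)$ is nonzero in $R$, and $f\notin\Id(E(R))$. The other inclusion is clear.
\end{proof}

\begin{lemma}\label{capelli}
The algebra $R$ satisfies the Capelli identities of order $c+1$.
\end{lemma}

\begin{proof}
Let $f$ be multilinear and alternating in $c+1$ variables, and evaluate these on words $w_1,\ldots,w_{c+1}$ in $X$. If two of the words coincide, the value is zero. Otherwise at least $r$ of them have length at least $r$, say $|w_1|\geq\cdots\geq|w_r|\geq r$. For $i\leq r$ write $w_i=u_iv_i$ with $|v_i|=i$.

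By \eqref{codim}, Lemma \ref{square} applies to $\Id(R)$. Choose an element of $\mathfrak a$ in which the identity permutation has coefficient $1$. It expresses $f(w_1,\ldots,w_r,\ldots)$ as a linear combination of the values $f(u_1v_{\pi(1)},\ldots,u_rv_{\pi(r)},\ldots)$ with $\pi\neq1$. The lengths $|u_i|$ strictly decrease and the lengths $|v_i|$ strictly increase. So each new tuple has the same total length and a strictly larger sum of squares of lengths. By descending induction on this sum, the value is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonaffine}]
Take $X$ and $c$ as above, and $\alpha,s$ as in \eqref{parameters}. By Lemma \ref{capelli} and Theorem \ref{fg}, $R$ is a subdirect product of graded subalgebras of $A$. Hence $\Id(E(A))\subseteq\Id(E(R))=\Gamma$, by Lemma \ref{hook}. The reverse inclusion holds because $\Gamma(A)=0$. Since $c=2^{O(n^{13})}$, part (2) follows from Lemma \ref{dimension}.
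\end{proof}

\section{Families of $T$-ideals}\label{sec families}

Codimensions are upper semicontinuous in the defining identities, and lower semicontinuous in the structure constants of a representing algebra. Theorem \ref{nonaffine} allows us to use both facts at once.

\begin{proof}[Proof of Theorem \ref{families}]
(1) We may assume $d\geq2$. Let $\mathcal P=\prod_{k\leq d}P_k^{k!}\setminus\{0\}$, and for $\tau\in\mathcal P$ let $\Gamma_\tau$ be the $T$-ideal generated by the entries of $\tau$. Every nonzero $T$-ideal generated in degree at most $d$ has this form. Theorem \ref{nonaffine} with $n=d$ gives a single finite dimensional superalgebra $\cA$ such that
$$\Gamma_\tau=\Id(E(A_\tau)),\qquad A_\tau=\cA/\Gamma_\tau(\cA),$$
for all $\tau$. By \eqref{span}, $\Gamma_\tau(\cA)$ is the image of a linear map that depends linearly on $\tau$. So $\mathcal P$ is a finite union of connected locally closed strata, on each of which the $A_\tau$ form a vector bundle of superalgebras.

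Fix a stratum and an integer $k$. The space $\Gamma_\tau\cap P_k$ is the image of a linear map that depends regularly on $\tau$. Hence $c_k(\Gamma_\tau)$ is upper semicontinuous. On the other hand, $c_k(\Gamma_\tau)$ is the rank of the map that sends $f\in P_k$ to the collection of multilinear functions $f^\varepsilon$ on $A_\tau$. Hence it is also lower semicontinuous, and therefore constant. So the spaces $\Gamma_\tau\cap P_k$ form a vector bundle of $\Sym_k$-modules, and their character is constant on the stratum. The strata do not depend on $k$, which proves (1).

(2) Suppose that for every $i$ there is a $T$-ideal $\Gamma_i$ with codimension sequence $\mathbf c$ that is not generated in degree at most $i$. Fix a nonprincipal ultrafilter. The ultraproducts of the spaces $\Gamma_i\cap P_k$ are the multilinear parts of a $T$-ideal over the ultrapower of $F$, and its codimension sequence is $\mathbf c$. By Kemer's solution of the Specht problem \cite{Kemer}, this $T$-ideal is generated in degree at most some $d$.

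Let $\Gamma_i'\subseteq\Gamma_i$ be generated by the elements of $\Gamma_i$ of degree at most $d$. For each $k$ we have $c_k(\Gamma_i')=c_k(\Gamma_i)$ for almost all $i$. By (1), almost all the $\Gamma_i'$ have one and the same codimension sequence, which must therefore be $\mathbf c$. Then $\Gamma_i'=\Gamma_i$ for almost all $i$, a contradiction. So $d_0$ exists, and the map in the statement is injective.

If $\mathbf c=(k!)_k$, the image is a point. Otherwise it is the image under a morphism of finitely many of the strata constructed in (1) for $d_0$, so it is constructible. A point of its closure is thus a limit along a curve in the image. Along this curve every space $\Gamma\cap P_k$ has constant dimension and varies algebraically, so it has a limit in its Grassmannian. Being stable under permutations, substitutions and multiplications is a closed condition. So the limit spaces are the multilinear parts of a $T$-ideal with codimension sequence $\mathbf c$, and the image is closed.
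\end{proof}

\end{document}
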